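\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BC}{\mathbb C}\newcommand{\BA}{\mathbb A}\newcommand{\BP}{\mathbb P}
\newcommand{\BG}{\mathbb G}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}\newcommand{\bP}{\mathbf P}\newcommand{\bZ}{\mathbf Z}
\newcommand{\CC}{\mathcal C}\newcommand{\CD}{\mathcal D}\newcommand{\CE}{\mathcal E}
\newcommand{\CI}{\mathcal I}\newcommand{\CJ}{\mathcal J}\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}\newcommand{\CR}{\mathcal R}\newcommand{\CS}{\mathcal S}
\newcommand{\CU}{\mathcal U}\newcommand{\CV}{\mathcal V}\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}\newcommand{\CY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}\newcommand{\fh}{\mathfrak h}\newcommand{\fj}{\mathfrak j}
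\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fv}{\mathfrak v}\newcommand{\fz}{\mathfrak z}
\newcommand{\g}{\gamma}\newcommand{\e}{\epsilon}\newcommand{\tW}{\tilde W}
\newcommand{\up}{\underline p}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\rdim}{rdim}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Lie}{Lie}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Affine Lusztig varieties of arbitrary conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\breve G$ be the loop group of a connected reductive group over $\BC(\!(\e)\!)$. The affine Lusztig variety $Y_w(\g)$ is nonempty exactly when the conjugacy class of $\g$ meets the Iwahori double coset of $w$. For regular semisimple $\g$, its nonemptiness and dimension are governed by an affine Deligne--Lusztig variety. For other elements this is no longer true.

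We give a nonemptiness criterion and a formula for the dimension modulo the centralizer, for all $w$ and all $\g$. The class of $\g$ behaves like a finite union of classes obtained from it by a rational form of Lusztig--Spaltenstein induction. We also determine the asymptotic cone of every topologically nilpotent adjoint orbit, and hence the closure order on the nilpotent orbits of a loop Lie algebra.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Conjugacy classes and Iwahori double cosets}
Let $\bG$ be a connected reductive group over $L=\BC(\!(\e)\!)$. Let $\CI$ be an Iwahori subgroup of $\breve G=\bG(L)$ and $\tW$ be the Iwahori--Weyl group. For $w\in\tW$ and $\g\in\breve G$, set
$$Y_w(\g)=\{g\CI\in\breve G/\CI;\ g^{-1}\g g\in\CI\dot w\CI\}.$$
The first questions about these affine Lusztig varieties are which conjugacy classes meet which double cosets, and how large the intersections are.

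Much is known when $\g$ is regular semisimple. The affine Grassmannian case was studied by Kottwitz--Viehmann \cite{KV}, Bouthier \cite{Bo} and Chi \cite{Chi}. He \cite{He1} proved that $Y_w(\g)$ is nonempty if and only if the associated affine Deligne--Lusztig variety $X_w(b)$ is, and that their dimensions differ by the dimension of an affine Springer fiber. The top-dimensional components were then studied by He \cite{He2} and Shimada \cite{Sh}.

In particular, for regular semisimple elements the Newton and Kottwitz invariants decide nonemptiness. They do not suffice in general. The two nontrivial unipotent classes of $\mathrm{SL}_2(L)$ have the same invariants and are conjugate over $\bar L$. Yet one meets $\CI\dot s_1\CI$ and not $\CI\dot s_0\CI$, while for the other the opposite holds. The purpose of this paper is to treat all elements.

\subsection{Main result}
Every $\g\in\breve G$ is uniquely a product $\g_0\exp X$, where $\g_0$ is semisimple with eigenvalues in $\BC^\times\e^{\mathbb Q}$, and $X$ is a topologically nilpotent element of the Lie algebra $\fh$ of $\bH=Z_\bG(\g_0)^\circ$. For a nilpotent element $e\in\fh$ with Slodowy slice $S_e$, consider the $L$-variety
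$$\Sigma_e(X)=\{h\in\bH/Z_\bH(X)^\circ;\ \Ad(h)X\in S_e\}.$$
We write $e\preceq X$ if some connected component of $\Sigma_e(X)_{\bar L}$ is Galois stable.

In general $Y_w(\g)$ is infinite-dimensional. We measure it modulo the centralizer of $\g$ (see \S\ref{sec:dim}), and subtract the corresponding dimension of the affine Springer fiber of $X$. The difference is denoted by $\rdim Y_w(\g)$.

In \S\ref{sec:main} we attach to $(w,\g_0)$ a finite set $\CE_w(\g_0)$ of pairs $(e,n)$, with $e\in\fh$ nilpotent and $n\in\mathbb Z$. It is read off from a reduction tree of $w$ and from Bruhat cells in complex reductive groups, and it does not involve $X$.

\begin{theorem}\label{thm:A}
Let $w\in\tW$ and $\g=\g_0\exp X\in\breve G$. Then $Y_w(\g)\neq\emptyset$ if and only if $e\preceq X$ for some $(e,n)\in\CE_w(\g_0)$. In this case
$$\rdim Y_w(\g)=\max\{n;\ (e,n)\in\CE_w(\g_0),\ e\preceq X\}.$$
\end{theorem}

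Thus $X$ enters only through the Galois action on finitely many finite sets.

\subsection{Comparison with induced classes}
Let $X=X_s+X_n$ be the Jordan decomposition. Lusztig--Spaltenstein induction \cite{LS} of the orbit of $X_n$ from $Z_\bH(X_s)$ gives a nilpotent orbit over $\bar L$. In \S\ref{sec:deg} we single out a union $\Ind(X)$ of finitely many $\bH(L)$-orbits inside it.

\begin{theorem}\label{thm:B}
Let $w\in\tW$ and $\g=\g_0\exp X$. Then $Y_w(\g)\ne\emptyset$ if and only if $Y_w(\g_0\exp e)\neq\emptyset$ for some $e\in\Ind(X)$, and
$$\rdim Y_w(\g)=\max_{e\in\Ind(X)}\rdim Y_w(\g_0\exp e).$$
In particular, nonemptiness and $\rdim$ depend on $X_s$ only through its centralizer, and not on its root valuations.
\end{theorem}

The set $\Ind(X)$ describes the asymptotic cone of the orbit of $X$.

\begin{theorem}\label{thm:C}
Let $X\in\fh$ be topologically nilpotent and $e\in\fh$ be nilpotent. The following are equivalent:
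\begin{enumerate}
\item $e\preceq X$;
\item $e$ lies in the $\e$-adic closure of $\Ind(X)$;
\item $e=\lim c_i^2\Ad(h_i)X$ for some $h_i\in\bH(L)$ and $c_i\in L^\times$ with $c_i\to0$.
\end{enumerate}
\end{theorem}

Over an algebraically closed field, the asymptotic cone is the closure of the induced orbit; see Borho--Kraft \cite{BK}. Over $p$-adic fields, such cones and their relation to wave-front sets were studied by Ciubotaru--Okada \cite{CO}, Nevins \cite{Ne} and Tsai \cite{Ts}. Tsai showed that the maximal orbits of a $p$-adic wave-front set need not be geometrically conjugate. By Theorem \ref{thm:C}, this does not happen for asymptotic cones over $L$. For nilpotent $X$, the theorem gives the closure order on nilpotent $\bH(L)$-orbits (Corollary \ref{cor:order}). The analogous order over a maximal unramified extension was studied by Okada \cite{Ok}.

We work in residue characteristic zero throughout, and we do not count irreducible components.

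\subsection{Strategy}
As in \cite{He1,He2}, Deligne--Lusztig reduction and the Hodge--Newton decomposition lead to a question on parahoric subalgebras $\fq$ of $\fh$: what are the largest nilpotent orbits that occur as reductions of conjugates of $X$ in $\fq$? For regular semisimple $X$ the answer is the regular orbit. We show that in general the answer is the same for $X$ and for $\Ind(X)$.

\begin{itemize}
\item Upper bound. A cover of the orbit of $X$ degenerates to a variety with canonical singularities. By theorems of Hogadi--Xu and Graber--Harris--Starr, every $L$-point of this variety is a limit of $L$-points of its open orbit.
\item Lower bound. We deform an element of $\Ind(X)$ to a conjugate of a multiple of $X$, inside a prescribed Iwahori subalgebra. A Slodowy slice does this for one Iwahori subalgebra. We reach the others by crossing walls, using Spaltenstein's argument with projective lines \cite{Sp}, \cite[\S4]{KL}. We run this argument on finite-dimensional formal models of arc spaces, in the spirit of Grinberg--Kazhdan \cite{GK}. The same models give the dimension formula.
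\end{itemize}

\section{Preliminary}

\subsection{Parahoric subalgebras and slices}\label{sec:not}
Let $\CO=\BC[\![\e]\!]$. Let $\bH$ be a connected reductive group over $L$ and $\breve H=\bH(L)$. We regard $\fh=\Lie\bH$ both as a vector space and as a variety over $L$. An element of $\fh$ is \emph{topologically nilpotent} if its eigenvalues in a faithful representation have positive valuation.

For a parahoric subgroup $\CQ$, let $\CQ^+$ be its pro-unipotent radical and $\bar\CQ=\CQ/\CQ^+$. The Lie algebras are $\fq,\fq^+,\bar\fq$. We fix a splitting $\bar\CQ\subset\CQ$, so that a nilpotent element $e\in\bar\fq$ is also a nilpotent element of $\fh$. Let $d_\CQ(e)$ be the dimension of its Springer fiber in the flag variety of $\bar\CQ$. This number decreases as the orbit of $e$ increases.

For an $\mathfrak{sl}_2$-triple in $\fh$ with nilpotent members $e,f$, set $S_e=e+\fh^f$. The map $\bH\times S_e\to\fh$ is smooth. We use three standard facts. In (b) and (c), $\kappa\supset\BC$ is an algebraically closed field.

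\smallskip
(a) If the triple lies in $\fq$, then $\fq=[\fq,e]\oplus\fq^f$, and every element of $e+\fq^+$ is $\CQ^+$-conjugate to an element of $S_e$. This follows from $\mathfrak{sl}_2$-theory and successive approximation; see \cite[\S5.2]{DB}.

(b) If $\bZ\subset\bH$ is connected, then $\bH\to\bH/\bZ$ is surjective on $\kappa(\!(\e)\!)$-points \cite[Theorem 1.9]{St}.

(c) Consider finitely many algebraic conditions on the residues, and inequalities on the valuations, of regular functions on $\bH$. If they have a solution over $\kappa(\!(\e)\!)$, they have one over $L$ (Ax--Kochen--Ershov).

\subsection{Decomposition of elements}
The group $\bar L^\times$ is the direct product of $\BC^\times\e^{\mathbb Q}$ and the group of principal units, and both factors are Galois stable. Applying this to the semisimple part of $\g\in\breve G$ gives $\g_s=\g_0\exp X_s$. Set $X=X_s+\log\g_u$. This is the decomposition $\g=\g_0\exp X$ of the introduction. It is unique and compatible with homomorphisms. The centralizers of $\g$ in $\bG$ and of $X$ in $Z_\bG(\g_0)^\circ$ have the same Lie algebra.

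\subsection{Dimension modulo the centralizer}\label{sec:dim}
For commensurable $\BC$-subspaces $U,U'$ of a vector space, set $[U:U']=\dim U/(U\cap U')-\dim U'/(U\cap U')$.

Let $\fz\subset\fh$ be the Lie algebra of a centralizer, and fix an $\CO$-lattice $\fz_0\subset\fz$. Let $\CK$ be a parahoric subgroup of $\breve H$, or its pro-unipotent radical. Then $\fz$ acts on $\breve H/\CK$ by vector fields. Let $S\subset\breve H/\CK$ be a smooth irreducible locally closed subvariety of finite type, and $s\in S$. Let $\fz(S,s)$ consist of the elements of $\fz$ that are tangent to $S$ at $s$. We set
$$\dim_\fz(S,s)=\dim S-[\fz(S,s):\fz_0],\qquad \dim_\fz Y=\sup_{s\in S\subset Y}\dim_\fz(S,s),$$
and $\dim_\fz\emptyset=-\infty$. This is the dimension of the quotient of $Y$ by the centralizer, computed on tangent spaces. Changing $\fz_0$ adds a constant.

The function $\dim_\fz(S,s)$ is lower semicontinuous in $s$, and it does not decrease when $S$ is enlarged. This has the following consequences.

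\smallskip
(a) For a finite union of locally closed subsets, $\dim_\fz$ is the maximum over the pieces.

(b) If $\phi:Y'\to Y$ is smooth and surjective of relative dimension $n$, and compatible with the $\fz$-actions, then $\dim_\fz Y'=\dim_\fz Y+n$.

(c) A surjective map that is compatible with the $\fz$-actions and injective on tangent spaces preserves $\dim_\fz$.

\smallskip
For (b), note that $\fz(\phi^{-1}S,s')=\fz(S,\phi(s'))$, and that after shrinking, any $S'\subset Y'$ lies in some $\phi^{-1}S$. For (c), after shrinking, $S'$ is \'etale over its image.

\section{Induced orbits}

In this section and the next, $\bH$ is any connected reductive group over $L$ and $X\in\fh$ is topologically nilpotent.

\subsection{The degeneration}\label{sec:deg}
Set $\bH_1=Z_\bH(X_s)$ and $\bZ=Z_\bH(X)^\circ=Z_{\bH_1}(X_n)^\circ$. Let $\fa$ be the center of $\fh_1$, and $\fa^{\rm reg}$ be its open subset of elements with centralizer $\bH_1$. Let $\CX_\fa$ be the normalization of $\fa\times\fh$ in the quasi-finite morphism
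$$\fa^{\rm reg}\times\bH/\bZ\to\fa\times\fh,\qquad(a,h\bZ)\mapsto(a,\Ad(h)(a+X_n)).$$
It is an affine $\bH$-variety over $L$, finite over $\fa\times\fh$. It depends only on $\bH_1$ and $X_n$. Over $\bar L$, it is the deformation that occurs in birational induction; see \cite[\S4]{Lo} and \cite{LMM}. We recall the properties that we need.

\begin{proposition}\label{prop:deg}
The map $\CX_\fa\to\fa$ is flat. Its fiber over $X_s$ is $\Spec L[\bH/\bZ]$. Its fiber over $0$ is geometrically integral and has canonical singularities. That fiber has a dense $\bH$-orbit, which is a finite cover of the induced nilpotent orbit.
\end{proposition}

\begin{proof}
We extend scalars to $\bar L$. The variety $\CW=\Spec\bar L[\bH_1/\bZ]$ is finite over $\fh_1$ and has symplectic singularities \cite[\S2]{Lo}. Choose a parabolic subgroup $\bP$ with Levi subgroup $\bH_1$, and set
$$\CY=\bH\times^{\bP}\bigl((\fa\times\CW)\times_{\fh_1}\Lie\bP\bigr).$$
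Then $\CY$ is normal, flat over $\fa$ and proper over $\fa\times\fh$. It contains $\fa^{\rm reg}\times\bH/\bZ$ as a dense open subset. Hence $\CX_\fa=\Spec\Gamma(\CY,\CO_\CY)$.

Each fiber $\CY_a$ has symplectic singularities, so it has rational singularities and trivial dualizing sheaf. By the theory of induced orbits, it has a dense orbit and is generically finite over its image in $\fh$. By Grauert--Riemenschneider vanishing, $H^i(\CY_a,\CO_{\CY_a})=0$ for $i>0$. So $\Gamma(\CY,\CO_\CY)$ is flat over $\fa$, with fibers $\Gamma(\CY_a,\CO_{\CY_a})$. For $a\in\fa^{\rm reg}$ we have $\CY_a=\bH\times^{\bH_1}\CW$. For $a=0$, the map from $\CY_0$ to its affinization is proper, birational and crepant. The statement follows.
\end{proof}

Let $\CX$ be the pullback of $\CX_\fa$ along $\BA^1\to\fa$, $c\mapsto c^2X_s$. It is normal, and it carries a finite map $(c,\mu):\CX\to\BA^1\times\fh$. We denote the fibers of $c$ by $\CX_c$. Let $\lambda$ be a Jacobson--Morozov cocharacter of $X_n$ in $\bH_1$. The formula $t\cdot(a,h\bZ)=(t^2a,h\lambda(t)\bZ)$ induces a $\BG_m$-action on $\CX$ that commutes with $\bH$. Under it, $c$ has weight $1$ and $\mu$ has weight $2$.

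Let $\CX^\circ$ be the open subset where $\rank\ad\mu=\dim\bH/\bZ$. It is the union of the dense orbits of the fibers, and it is smooth over $\BA^1$. By \S\ref{sec:not}(b),

\smallskip
(a) if $x\in\CX^\circ(\kappa(\!(\e)\!))$ and $c(x)\neq0$, then $\mu(x)$ is $\bH(\kappa(\!(\e)\!))$-conjugate to $c(x)^2X$.

\smallskip
We define
$$\Ind(X)=\mu(\CX_0^\circ(L)).$$
It is a union of nilpotent $\breve H$-orbits, and these are finite in number. If $X$ is nilpotent, then $\Ind(X)$ is the $\breve H$-orbit of $X$.

\subsection{Rational points}

\begin{lemma}\label{lem:klt}
The set $\CX_0^\circ(L)$ is $\e$-adically dense in $\CX_0(L)$.
\end{lemma}

\begin{proof}
Let $x\in\CX_0(L)$, and let $\CX_0'\to\CX_0$ be a projective resolution. By \cite[Theorem 1.3]{HX}, the fiber of a proper birational morphism over a point of a klt variety contains a rationally connected subvariety defined over the residue field of that point. A smooth projective rationally connected variety over $L$ has an $L$-point; see \cite{GHS} and \cite[Th\'eor\`eme 7.5]{CT}. So $x$ lifts to $x'\in\CX_0'(L)$. By the implicit function theorem, every neighborhood of $x'$ in $\CX'_0(L)$ is Zariski dense. Hence it meets the preimage of $\CX_0^\circ$.
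\end{proof}

Let $e\in\fh$ be nilpotent, and set $\CS_e=\mu^{-1}(S_e)\subset\CX$. The map $\bH\times\CS_e\to\CX$ is smooth. So $\CS_e$ is normal and flat over $\BA^1$, and $\CX^\circ\cap\CS_e$ is dense in each of its fibers. We twist the $\BG_m$-action by the inverse of the cocharacter of the triple of $e$. The resulting action preserves $\CS_e$ and contracts $\BA^1\times S_e$ to $(0,e)$.

\begin{lemma}\label{lem:slice}
We have $e\preceq X$ if and only if $e\in\mu(\CX_0(L))$, if and only if $\CS_e(L)\neq\emptyset$.
\end{lemma}

\begin{proof}
Since $\CS_e$ is finite over $\BA^1\times S_e$, every point of $\CS_e$ has a limit under the contraction, and this limit lies over $(0,e)$. This gives the second equivalence.

It also shows that each connected component of $(\CS_e)_{\bar L}$ contains exactly one point over $(0,e)$. Each component is irreducible and dominates $\BA^1$. Its part over $c\neq0$ is the product of $\BG_m$ with its fiber over $1$. The variety $\Sigma_e(X)$ is smooth, and it is dense and open in the fiber of $\CS_e$ over $1$. We obtain a Galois equivariant bijection between $\pi_0(\Sigma_e(X)_{\bar L})$ and the set of points of $\CX_0(\bar L)$ over $e$.
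\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
By Lemmas \ref{lem:slice} and \ref{lem:klt}, (1) implies (2). Since $\CX^\circ$ is smooth over $\BA^1$, every point of $\CX_0^\circ(L)$ is a limit of points of $\CX^\circ(L)$ with $c\neq0$. So (2) implies (3), by \S\ref{sec:deg}(a). Finally, $\Ad(\breve H)S_e(L)$ is a neighborhood of $e$. So (3) implies $\CS_e(L)\neq\emptyset$, which gives (1). \qed

\subsection{The closure order}
Suppose that $\bH$ is the base change of a complex group $H$. Fix a topological generator $\sigma$ of the Galois group of $L$. Let $e\in\Lie H$ be nilpotent and $a\in\pi_0(Z_H(e))$. Choose a lift $\dot a$ of finite order that centralizes the triple of $e$, and $g\in H(\bar L)$ with $g^{-1}\sigma(g)=\dot a$. Let $\mathbb O_{e,a}$ be the $\breve H$-orbit of $\Ad(g)e$. By Galois cohomology, every nilpotent $\breve H$-orbit is of this form.

\begin{corollary}\label{cor:order}
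The orbit $\mathbb O_{e',a'}$ lies in the closure of $\mathbb O_{e,a}$ if and only if the map $h\mapsto\dot a'h\dot a^{-1}$ preserves a connected component of the complex variety
$$\{h\in H/Z_H(e)^\circ;\ \Ad(h)e\in S_{e'}\}.$$
\end{corollary}

\begin{proof}
The map $h\mapsto g'hg^{-1}$ identifies this variety over $\bar L$ with $\Sigma_{\Ad(g')e'}(\Ad(g)e)$. It carries the given action on components to the action of $\sigma$. Now apply Theorem \ref{thm:C}.
\end{proof}

\section{Reductions in parahoric subalgebras}

\subsection{The statement}
Let $\CQ$ be a parahoric subgroup of $\breve H$. Let $\CR_\CQ(X)$ be the image of $\Ad(\breve H)X\cap\fq$ in $\bar\fq$. It is a union of nilpotent orbits. For $e\in\CR_\CQ(X)$, set
$$Y_{\CQ,e}=\{h\CQ\in\breve H/\CQ;\ \Ad(h^{-1})X\in\Ad(\bar\CQ)e+\fq^+\}.$$
Let $\CN_\CQ(X)$ be the set of nilpotent $e\in\bar\fq$ with $e\preceq X$. Let $\fz=\Lie\bZ$.

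\begin{theorem}\label{thm:red}
(1) We have $\CR_\CQ(X)\subset\CN_\CQ(X)\subset\overline{\CR_\CQ(X)}$, where the bar denotes Zariski closure.

(2) There is an integer $\delta_X$, independent of $\CQ$, such that for all $e\in\CR_\CQ(X)$,
$$\dim_\fz Y_{\CQ,e}\le\delta_X-d_\CQ(e).$$
Equality holds if the orbit of $e$ is maximal in $\CR_\CQ(X)$.
\end{theorem}

Taking for $\CQ$ an Iwahori subgroup, we see that $\delta_X$ is $\dim_\fz$ of the affine Springer fiber of $X$. The proof occupies the rest of this section.

\subsection{Local models}\label{sec:model}
Let $\CV$ be one of $\CX,\CX_0,\CX_1$. Let $x\in\CV(L)$ be a point of $\CX_0^\circ$ or $\CX_1^\circ$, and let $\fz_x$ be the centralizer of $\mu(x)$ in $\fh$. A \emph{deformation} of $x$ over a local Artin $\BC$-algebra $(A,\fm_A)$ is a point $x_A\in\CV(A\otimes_\BC L)$ that lifts $x$ and satisfies $c(x_A)\in A$. We use two deformation functors.
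\begin{itemize}
\item Let $\CQ$ be a parahoric subgroup with $\mu(x)\in\fq$. Then $D_\CQ(A)$ is the set of deformations with $\mu(x_A)\in\fq\otimes A$, modulo $\exp(\fq^+\otimes\fm_A)$.
\item Let $\CJ$ be an Iwahori subgroup with $\mu(x)\in\fj^+$. Then $D^+_\CJ(A)$ is the set of deformations with $\mu(x_A)\in\fj^+\otimes A$, modulo $\exp(\fj\otimes\fm_A)$.
\end{itemize}
Each is the quotient of a functor that preserves fiber products by a smooth group functor. The kernel of $dc$ on the tangent space of $D_\CQ$ is
$$([\fh,\mu(x)]\cap\fq)/[\fq^+,\mu(x)].$$
This is a quotient of two lattices, so it is finite-dimensional. The same holds for $D_\CJ^+$. By \cite{Sch}, both functors have a hull, that is, a minimal versal complete noetherian local ring. Every versal ring is a power series ring over the hull.

The formal deformation $x_R$ over a versal ring $R$ may have poles of unbounded order in $\e$. We therefore pass to a closed subset of $\Spec R$. Choose an equivariant closed embedding of $\CV$ in a representation $V$ of $\bH$. Let $\Lambda\subset V$ be a lattice stable under $\CQ$, respectively $\CJ$. The coordinates of $x_R$ in $V/\Lambda$ generate an ideal of $R$, which depends only on the equivalence class of $x_R$. Let $B$ be its zero set.

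Consider a point of $B$, and let $\kappa$ be an algebraic closure of its residue field. It gives $x_\kappa\in\CV(\kappa(\!(\e)\!))$, with $c(x_\kappa)\in\kappa$ and with $\mu(x_\kappa)$ in a fixed lattice. As $(c,\mu)$ is finite, the poles of $x_\kappa$ are bounded independently of the point and of $\Lambda$. Hence $B$ is the same for all large $\Lambda$. We call it the \emph{bounded locus}. Its formation commutes with pullback of formal deformations. Moreover, $x_\kappa\in\CX^\circ$, because a nonzero minor of $\ad\mu(x)$ stays nonzero for $x_\kappa$.

Let $B_\CJ$ be the bounded locus of the hull of $D_\CJ^+$. Fix a lattice $\fz_0\subset\fz_x$, and set
$$\delta(\CV,x,\CJ)=\dim B_\CJ-[\fj\cap\fz_x:\fz_0].$$

\subsection{Changing the Iwahori subgroup}
Let $R$ be versal for $D_\CQ$. Reducing $\mu$ gives a map $\bar\mu:\Spec R\to\bar\fq$. Let $\tilde S$ be the pullback along $\bar\mu$ of the Springer resolution of the nilpotent cone of $\bar\fq$. Let $\tilde B\subset\tilde S$ be the preimage of the bounded locus. The closed points of $\tilde S$ are the Iwahori subgroups $\CJ\subset\CQ$ with $\mu(x)\in\fj^+$.

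\begin{lemma}\label{lem:comp}
The completed local ring $R'$ of $\tilde S$ at $\CJ$ is versal for $D^+_\CJ$, and its bounded locus is the preimage of $\tilde B$. If $R$ is the hull, then the dimension of $\tilde B$ at $\CJ$ is
\begin{equation}\label{eq:comp}
\delta(\CV,x,\CJ)+\dim\bar\CQ+[\fq^+\cap\fz_x:\fz_0].
\end{equation}
\end{lemma}

\begin{proof}
Let $\fn^-\subset\bar\fq$ be the nilradical of a Borel subalgebra opposite to $\fj/\fq^+$. An $A$-point of $R'$ is a pair $(s,\eta)$, with $s:R\to A$ and $\eta\in\fn^-\otimes\fm_A$, such that $\mu(\exp(-\eta)x_s)\in\fj^+\otimes A$. We send it to the class of $\exp(-\eta)x_s$.

Let $A'\to A$ be surjective, and let $x'$ represent a lift of this class to $D^+_\CJ(A')$. We may assume that $x'$ lifts $\exp(-\eta)x_s$ itself. Lift $\eta$ to $\eta'$. By the versality of $R$, there is a lift $s'$ of $s$ such that $x_{s'}$ and $\exp(\eta')x'$ agree in $D_\CQ(A')$. Since $\fq^+$ is an ideal of $\fq$ contained in $\fj$, the pair $(s',\eta')$ is an $A'$-point of $R'$ that maps to the class of $x'$. So $R'$ is versal. The statement on bounded loci follows by taking $\Lambda$ to be $\CQ$-stable.

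If $R$ is the hull, then the kernel of our map on tangent spaces is isomorphic to $\fn^-\oplus[\fj,\mu(x)]/[\fq^+,\mu(x)]$. Hence $R'$ is a power series ring in
$$\dim\bar\CQ-[\fj\cap\fz_x:\fq^+\cap\fz_x]$$
variables over the hull of $D_\CJ^+$. This gives \eqref{eq:comp}.
\end{proof}

\begin{proposition}\label{prop:const}
The number $\delta(\CV,x,\CJ)$ is the same for all $\CJ$ with $\mu(x)\in\fj^+$.
\end{proposition}

\begin{proof}
An affine root that is positive on two alcoves is positive along any minimal gallery between them. So it suffices to compare adjacent Iwahori subgroups $\CJ,\CJ'$. Let $\CQ$ be the parahoric subgroup of their common wall. Then $\mu(x)\in\fj^+\cap\fj'^+=\fq^+$, and the closed fiber of $\tilde B\to B$ is $\BP^1$. By \eqref{eq:comp}, we must show that $\tilde B$ has dimension $m=\dim\tilde B$ at every point of this line.

Let $F=B\cap\bar\mu^{-1}(0)$. The Springer resolution is a line bundle over $\BP^1$, and $F\times\BP^1\subset\tilde B$ is the preimage of its zero section. So it is locally defined by one equation.

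If $\dim(F\times\BP^1)=m$, we are done. Otherwise, let $E$ be an $m$-dimensional irreducible component of $\tilde B$. By properness, $E$ meets the closed fiber. So $E\cap(F\times\BP^1)$ has dimension $m-1$, and therefore contains an irreducible component of $F\times\BP^1$. Hence $E$ contains the whole closed fiber. As $E$ is irreducible and proper over a complete local ring, it has dimension $m$ at all its closed points.
\end{proof}

From now on we write $\delta(\CV,x)$ for this number.

\subsection{The base case}

\begin{proposition}\label{prop:base}
For $x\in\CX_0^\circ(L)$, we have $\delta(\CX,x)=\delta(\CX_0,x)+1$.
\end{proposition}

\begin{proof}
Let $e=\mu(x)$, and choose a triple for $e$. The corresponding image of $\mathrm{SL}_2(\CO)$ fixes a rational point $y$ of the building. So the triple lies in the parahoric subalgebra $\fq$ of $y$.

The slice $S_e$ meets the orbit of $e$ transversally in one point. Hence $\CS_e\to\BA^1$ is \'etale at $x$. By the contracting action, the component of $\CS_e$ through $x$ maps isomorphically to $\BA^1$. We obtain a section $c\mapsto x_c$ of $\CX^\circ$, with
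$$\mu(x_c)=e+\sum_{j>0}c^jv_j,\qquad v_j\in\fh^f.$$

We first show that all $v_j$ lie in $\fq^+$. Choose a finite extension $L'$ over which $\bH$ splits and $y$ is hyperspecial. Let $\fq'$ be the parahoric subalgebra of $y$ over $L'$, so that $\fq^+=\fh\cap\fq'^+$. Suppose that some $v_j\notin\fq^+$. After enlarging $L'$, there is a nonzero $c\in\CO_{L'}$ such that the $c^jv_j$ all lie in $\fq'$, but not all in $\fq'^+$. The reduction $z\in\bar\fq'$ of $\mu(x_c)$ then lies in the Slodowy slice of the reduction $\bar e$ of $e$, and $z\neq\bar e$. It is nilpotent, since $\mu(x_c)$ is conjugate to the topologically nilpotent element $c^2X$. Therefore
$$\rank\ad z>\rank\ad\bar e=\rank\ad e=\rank\ad\mu(x_c).$$
Here the first equality holds because both ranks are determined by the weights of the triple. Rank cannot increase under reduction, so this is a contradiction.

Let $R$ be the completed local ring of $\bar\CQ\times\BA^1_\BC$ at $(1,0)$. We claim that the family $q\cdot x_c$ is versal for $D_\CQ$. Let $A'\to A$ be a small extension with kernel $I$. Let $x'$ be a deformation over $A'$ that lifts $q\cdot x_c$, with $\mu(x')\in\fq\otimes A'$. After translating by a lift of $q$, we may assume that $q=1$. By \S\ref{sec:not}(a), there is $\xi\in\fq\otimes I$ such that $\exp(-\xi)x'$ lies in $\CS_e$. Then $x'=\exp(\xi)x_{c'}$, where $c'=c(x')$. This is equivalent to $\exp(\bar\xi)x_{c'}$, where $\bar\xi$ is the image of $\xi$ in $\bar\fq\otimes I$. The claim follows.

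The bounded locus of $R$ is all of $\Spec R$. The map $\bar\mu(q,c)=\Ad(q)\bar e$ does not depend on $c$. Choose $\CJ\subset\CQ$ with $e\in\fj^+$. By Lemma \ref{lem:comp}, $D_\CJ^+$ has a versal ring of the form $R''[\![c]\!]$, whose bounded locus is everything. So setting $c=0$ lowers the dimension of the bounded locus by one. The same then holds for the hull. Finally, the hull for $\CX_0$ is the quotient by $c$ of the hull for $\CX$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:red}(1)}
Let $e\in\CR_\CQ(X)$. By \S\ref{sec:not}(a), $X$ is $\breve H$-conjugate to an element of $S_e$. Hence $e\preceq X$.

Now let $e\in\CN_\CQ(X)$. By Theorem \ref{thm:C}, there is $x\in\CX_0^\circ(L)$ with $\mu(x)\in e+\fq^+$. Choose an Iwahori subgroup $\CJ\subset\CQ$ with $\mu(x)\in\fj^+$. By Propositions \ref{prop:const} and \ref{prop:base}, the function $c$ does not vanish identically on the bounded locus $B_\CJ$ for $\CX$.

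A point of $B_\CJ$ with $c\neq0$ gives $x_\kappa\in\CX^\circ(\kappa(\!(\e)\!))$ with $c(x_\kappa)\in\kappa^\times$. The reduction of $\mu(x_\kappa)$ in $\bar\fq\otimes\kappa$ is nilpotent and specializes to $e$. So it lies in a nilpotent orbit $C$ with $e\in\bar C$. By \S\ref{sec:deg}(a), $c(x_\kappa)^{-2}\mu(x_\kappa)$ is conjugate to $X$, and its reduction also lies in $C$. By \S\ref{sec:not}(c), $C\subset\CR_\CQ(X)$. \qed

\subsection{Proof of Theorem \ref{thm:red}(2)}
Take $\CV=\CX_1$, and let $x$ be the base point of $\bH/\bZ$, so that $\mu(x)=X$. Set $\delta_X=\delta(\CX_1,x)$. Let $Y^+$ be the preimage of $Y_{\CQ,e}$ in $\breve H/\CQ^+$. By \S\ref{sec:dim}(b), $\dim_\fz Y^+=\dim_\fz Y_{\CQ,e}+\dim\bar\CQ$. By conjugating $\CQ$, we may move any given point of $Y^+$ to the identity coset.

Suppose that the identity coset lies in $Y^+$. Let $B$ be the bounded locus of the hull $R$ of $D_\CQ$. Let $B_e\subset B$ be the preimage of the orbit of $e$. It is closed, because the closed point maps to that orbit. Over $B_e$, the map $\tilde B\to B$ is a fibration with fibers of dimension $d_\CQ(e)$. So \eqref{eq:comp} gives
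\begin{equation}\label{eq:Be}
\dim B_e-[\fq^+\cap\fz:\fz_0]\le\delta_X+\dim\bar\CQ-d_\CQ(e).
\end{equation}
By \S\ref{sec:deg}(a) and \S\ref{sec:not}(c), $\bar\mu$ maps $B$ into $\CR_\CQ(X)$. If the orbit of $e$ is maximal there, then $B=B_e$, and \eqref{eq:Be} is an equality. It remains to compare $\dim_\fz Y^+$ with the left side of \eqref{eq:Be}.

For $s=h\CQ^+\in S\subset Y^+$, let $T\subset\fh$ be the preimage of $T_sS\subset\fh/\Ad(h)\fq^+$. We have $[T:\fq^+]=\dim S$ and $T\cap\fz=\fz(S,s)$. Hence
\begin{equation}\label{eq:T}
\dim_\fz(S,s)+[\fq^+\cap\fz:\fz_0]=\bigl[\,[T,X]:[\fq^+,X]\,\bigr].
\end{equation}

\emph{Upper bound.} Given $(S,s)$, we may assume that $s$ is the identity coset. Let $r$ be the right side of \eqref{eq:T}. A local lift $h$ of $S$ to $\breve H$ gives a deformation $h^{-1}x$ over $\hat\CO_{S,s}$ with bounded poles. It is induced by a map $\Spec\hat\CO_{S,s}\to\Spec R$ with image in $B_e$, whose tangent map has rank $r$. This map embeds a smooth subscheme of dimension $r$. So $r\le\dim B_e$.

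\emph{Lower bound.} Let $d=\dim\bH/\bZ$. For a surjective linear map $\pi:\fh\to L^d$, let $J(h)$ be the determinant of $\pi\circ\Ad(h^{-1}):[\fh,X]\to L^d$ in fixed bases. As $\bZ$ preserves a symplectic form on $[\fh,X]$, this is a regular function of $h^{-1}x\in\CX_1$. Since $\mu$ is finite on $\CX_1$, $\val J(h)$ is bounded below for $h\CQ^+\in Y^+$. We choose $\pi$ so that the minimum is finite. After conjugating $\CQ$ and $\pi$, we may assume that it is attained at $h=1$.

Let $l=[\pi(\fq):\pi[\fq^+,X]]$ and $\Lambda=\e^l\pi(\fq)$. Choose a subspace $\fv\subset\fq^+$ such that $v\mapsto\pi[v,X]$ maps $\fv$ isomorphically onto $\pi[\fq^+,X]/\Lambda$. Let $\Spec R_1$ be a reduced irreducible component of $B_e$ of maximal dimension, and set $R_2=R_1[\![\fv^*]\!]$. Over $R_2$ we have the element
$$X'=\Ad(\exp v)\mu(x_R),$$
where $v$ is the universal element of $\fv$. By construction, the map $\Spec R_2\to\pi(\fq)/\Lambda$ given by $\pi(X')$ is injective on Zariski tangent spaces. So the coordinates of $\pi(X'-X)$ modulo $\Lambda$ generate the maximal ideal of $R_2$. Their span contains a system of parameters, and hence $\dim R_2$ algebraically independent elements.

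Let $\kappa$ be an algebraic closure of the fraction field of $R_2$. By \S\ref{sec:deg}(a), $X'=\Ad(h^{-1})X$ for some $h\in\bH(\kappa(\!(\e)\!))$. Let $S\subset Y^+$ be a smooth variety of which $h\CQ^+$ is a geometric generic point. We form $T$ at this point and extend all lattices to $\kappa$. The space
$$U=\Ad(h^{-1})[T,X]$$
contains $[\fq^+,X']$. It also contains $\partial X'=-\Ad(h^{-1})[(\partial h)h^{-1},X]$, for every $\BC$-derivation $\partial$ of $\kappa$.

By specialization to $X$, the map $\pi[\,\cdot\,,X']:\fq^+\to\pi(\fq)$ has a maximal minor of valuation at most $l$. So $J(h)\neq0$ and $\pi(U)\supset\Lambda$. The derivations show that $\dim\pi(U)/\Lambda\ge\dim R_2=\dim B_e+\dim\fv$. By \S\ref{sec:not}(c), $\val J(h)\ge\val J(1)$. Therefore
$$\bigl[\,[T,X]:[\fq^+,X]\,\bigr]=[\pi(U):\pi[\fq^+,X]]+\val J(h)-\val J(1)\ge\dim B_e.$$
The same inequality holds at a general closed point of $S$. By \eqref{eq:Be} and \eqref{eq:T}, this finishes the proof. \qed

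\section{Nonemptiness and dimension of affine Lusztig varieties}

We return to $\g=\g_0\exp X\in\breve G$ and $\bH=Z_\bG(\g_0)^\circ$. With $\fz=\Lie Z_\bG(\g)$, we set
$$\rdim Y_w(\g)=\dim_\fz Y_w(\g)-\delta_X.$$
This is independent of the lattice $\fz_0$.

\subsection{Reduction paths}
The Deligne--Lusztig reduction \cite[proof of Theorem 1.6]{DL} uses only relative positions, so it applies to every $\g$. Let $s$ be a simple reflection.
\begin{itemize}
\item If $\ell(sws)=\ell(w)$, then $Y_w(\g)\cong Y_{sws}(\g)$.
\item If $\ell(sws)=\ell(w)-2$, then $Y_w(\g)$ is the disjoint union of an $\BA^1$-bundle over $Y_{sws}(\g)$ and a $\BG_m$-bundle over $Y_{sw}(\g)$.
\end{itemize}

By \cite[Propositions 2.4 and 2.7]{HN}, conjugations by simple reflections that do not increase the length take any element of $\tW$ to a minimal length element $ux$ of its class, of the following form. The element $x$ is straight, that is, $\ell(x^n)=n\ell(x)$ for all $n\geq 0$. There is a set $K$ of simple reflections such that $W_K$ is finite, $xKx^{-1}=K$, $x$ is minimal in $W_Kx$, and $u\in W_K$. We take $K$ as small as possible. Then $u$ has minimal length in an elliptic $\Ad(x)$-twisted conjugacy class of $W_K$; see \cite[\S7]{He3}.

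Repeating the two steps until only such elements remain gives a reduction tree of $w$, as in \cite{HNY}. We fix one. For a path $\up$ from $w$ to an end point, let $u_{\up}x_{\up}$ be the end point and $\ell(\up)$ be the number of steps of the second kind. By \S\ref{sec:dim},
\begin{equation}\label{eq:DL}
\dim_\fz Y_w(\g)=\max_{\up}\bigl(\ell(\up)+\dim_\fz Y_{u_{\up}x_{\up}}(\g)\bigr).
\end{equation}

\subsection{The Hodge--Newton decomposition}
Fix an end point $ux$, with its set $K$. Let $\nu$ be the Newton vector of $x$. For sufficiently divisible $n$, the element $x^n$ is the translation by $n\nu$ and commutes with $W_K$. Let $\bM$ be the centralizer of $\nu$. Let $\bN,\bN'$ be the unipotent radicals of the two parabolic subgroups defined by $\pm\nu$, labeled so that $\dot x^n$ contracts $\bN(L)$. We have the Iwahori decomposition $\CI=\CU\CI_\bM\CU'$, with $\CU\subset\bN(L)$ and $\CU'\subset\bN'(L)$.

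Let $\CP$ be the intersection of $\breve M$ with the standard parahoric subgroup of type $K$. Since $W_K$ fixes $\nu$, it is a parahoric subgroup of $\breve M$ with Weyl group $W_K$, and it normalizes $\CU$ and $\CU'$. Since $x$ is straight, every inversion of $x^{\pm1}$ is an inversion of $x^{\pm n}$. Hence $\dot x$ normalizes $\CI_\bM$ and $\CP$, and
$$\dot x\,\CU\dot x^{-1}\subset\CU,\qquad\dot x^{-1}\CU'\dot x\subset\CU'.$$
Set $\CC=\CI_\bM\dot u\dot x\CI_\bM\subset\CP\dot x$. The next lemma is the form of the Hodge--Newton decomposition of \cite{GHKR} and \cite[Theorem 3.4]{He1} that we need. We include a proof that applies to all elements.

\begin{lemma}\label{lem:HN}
Every element of $\CI\dot u\dot x\CI$ is $\CI$-conjugate to an element of $\CC$. An element of $\bG$ that conjugates one element of $\CP\dot x$ to another lies in $\bM$.
\end{lemma}

\begin{proof}
The inclusions above give $\CI\dot u\dot x\CI=\CU\CC\CU'$. For $z$ in this set, they also give $z^i\in\CU\CP\dot x^i\CU'$ for $i\geq1$.

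Let $\CD\cong\CU$ be the $\CU$-orbit of the base point of $(\bG/\bM\bN')(L)$. It is stable under $\CI$ and $\CP$, and $\dot x\CD\subset\CD$. So the sets $z^i\CD$ form a decreasing sequence of cosets of the subgroups $\dot x^i\CU\dot x^{-i}$, which shrink to $1$. They have a single common point, and it is fixed by $z$. After conjugating by $\CU$, we may therefore assume that $z=mv$, with $m\in\CC$ and $v\in\CU'$. The product $v'=\cdots(m^{-2}vm^2)(m^{-1}vm)v$ converges in $\CU'$, and $z=v'^{-1}mv'$.

For $m\in\CP\dot x$, a sufficiently divisible power $m^n$ is the product of an element of $\CP$ and a central element of $\breve M$ representing $x^n$. So in every representation of $\bG$, the grading by valuations of the eigenvalues of $m$ is, up to a fixed sign, the grading by $\nu$. This gives the second statement.
\end{proof}

Let $\bar B$ be the image of $\CI_\bM$ in $\bar\CP$. Write $\bar\CP\bar x=\CP\dot x/\CP^+$. Then $\CC$ is the preimage of $\bar\CC=\bar B\dot u\bar B\bar x$.

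\begin{lemma}\label{lem:smooth}
The conjugation map $\bar\CP\times^{\bar B}\bar\CC\to\bar\CP\bar x$ is smooth of relative dimension $\ell(u)$.
\end{lemma}

\begin{proof}
At $z\in\bar\CC$, the image of the differential contains $\Lie\bar B+(1-\Ad z)\bar\fp$. Its annihilator thus consists of elements of the nilradical of $\Lie\bar B$ that are fixed by $z$. As $u$ is elliptic of minimal length, the unipotent radical of $\bar B$ acts freely on $\bar\CC$ by conjugation \cite[Theorem 3.6]{HL}. So the annihilator is zero.
\end{proof}

\subsection{Markings}
A \emph{marking} of $\g_0$ at $ux$ is an element $g\in\breve G$ with $g^{-1}\g_0g\in\CP\dot x$. By Lemma \ref{lem:HN}, all markings lie in one coset $g\breve M$, and $g^{-1}\bH g\subset\bM$.

\begin{lemma}\label{lem:mark}
(1) We have $g^{-1}\g g\in\CP\dot x$ if and only if $g$ is a marking and $X\in\Ad(g)\fp$.

(2) If $g$ is a marking, then $\fq_g=\fh\cap\Ad(g)\fp$ is the Lie algebra of a parahoric subgroup $\CQ_g$ of $\breve H$, and $\fq_g^+=\fh\cap\Ad(g)\fp^+$. The markings form finitely many double cosets $\breve Hg\CP$.
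\end{lemma}

\begin{proof}
We may assume that $g=1$.

(1) Suppose that $\g\in\CP\dot x$. Then $\Ad(\g)$ preserves the lattice $\fp\subset\Lie\bM$. So its eigenvalues there are units, and their residues are the eigenvalues of $\Ad(\g_0)$. By Hensel's lemma, $\fp$ is the sum of its intersections with the eigenspaces of $\Ad(\g_0)$. Hence $\fp$ is stable under $\Ad(\g_0)$, under $\exp(\ad X)$, and under $\ad X$. The normalizer of $\fp$ is the sum of $\fp$ and the center of $\Lie\bM$. As $X$ is topologically nilpotent, $X\in\fp$. Thus $\exp X\in\CP$ and $\g_0\in\CP\dot x$. The converse is clear.

(2) The element $\g_0$ fixes the barycenter $y$ of the facet of $\CP$ in the reduced building of $\bM$. Choose a finite extension $L'$ over which $\bM$ splits and $y$ is hyperspecial. The image of $\g_0$ in the corresponding group $\bM_{\rm ad}(\CO_{L'})$ is semisimple with constant eigenvalues. So it is conjugate in that group to a constant element. Hence $y$ lies in the apartment of a maximal torus of $\bH_{L'}$. As $y$ is Galois fixed, it lies in the image of the building of $\bH$ over $L$. Intersecting the filtrations at $y$ with $\fh$ gives the first statement.

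The group $\breve H$ contains the connected center of $\breve M$, and acts on its building with a fundamental domain that is bounded and contained in an apartment of $\bM$. This gives the finiteness.
\end{proof}

For a marking $g$, let $\Omega_g$ be the set of nilpotent $e\in\bar\fq_g$ such that the image of $g^{-1}\g_0\exp(e)g$ in $\bar\CP\bar x$ is $\bar\CP$-conjugate to an element of $\bar\CC$. This is the nonemptiness condition for a classical Lusztig variety. By Lemma \ref{lem:smooth}, $\Omega_g$ is an open union of orbits in the nilpotent cone of $\bar\fq_g$.

\subsection{Proofs of the main theorems}\label{sec:main}
We define
$$\CE_w(\g_0)=\bigl\{\bigl(e,\ \ell(\up)+\ell(u_{\up})-d_{\CQ_g}(e)\bigr)\bigr\}.$$
Here $\up$ runs over the paths of the reduction tree, $g$ over representatives of the double cosets of markings of $\g_0$ at $u_{\up}x_{\up}$, and $e$ over representatives of the orbits in $\Omega_g$.

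\begin{proof}[Proof of Theorem \ref{thm:A}]
By \eqref{eq:DL}, it suffices to consider an end point $ux$. By Lemma \ref{lem:HN}, $Y_{ux}(\g)$ is the image of
$$Y'=\{g\CI_\bM;\ g^{-1}\g g\in\CC\}$$
under the embedding in $\breve G/\CI$ of a translate of $\breve M/\CI_\bM$. By Lemma \ref{lem:smooth}, the projection of $Y'$ to $\{g\CP;\ g^{-1}\g g\in\CP\dot x\}$ is smooth of relative dimension $\ell(u)$.

By Lemma \ref{lem:mark}, the image of this projection is the union of the images of the maps
$$Y_{\CQ_g,e}\to\breve G/\CP,\qquad h\CQ_g\mapsto hg\CP.$$
Here $g$ runs over finitely many markings, and $e$ over the orbits in $\Omega_g\cap\CR_{\CQ_g}(X)$. These maps are injective on tangent spaces. So \S\ref{sec:dim} gives
$$\dim_\fz Y_{ux}(\g)=\ell(u)+\max_{g}\ \max_{e\in\Omega_g\cap\CR_{\CQ_g}(X)}\dim_\fz Y_{\CQ_g,e}.$$

Since $\Omega_g$ is open, it contains every nilpotent orbit that is larger than one of its orbits. By Theorem \ref{thm:red}(2), the inner maximum is therefore the maximum of $\delta_X-d_{\CQ_g}(e)$ over those maximal orbits of $\CR_{\CQ_g}(X)$ that lie in $\Omega_g$. By Theorem \ref{thm:red}(1), $\CR_{\CQ_g}(X)$ and $\CN_{\CQ_g}(X)$ have the same maximal orbits. Hence
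$$\rdim Y_{ux}(\g)=\max_g\ \max_{e\in\Omega_g,\ e\preceq X}\bigl(\ell(u)-d_{\CQ_g}(e)\bigr).$$
The left side is $-\infty$ exactly when $Y_{ux}(\g)=\emptyset$, and the right side is $-\infty$ exactly when there is no such pair $(g,e)$. This proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The set $\Ind(X)$ is a finite union of orbits, and $\Ind(e')$ is the orbit of $e'$ for nilpotent $e'$. By Theorem \ref{thm:C}, we thus have $e\preceq X$ if and only if $e\preceq e'$ for some $e'\in\Ind(X)$. Now apply Theorem \ref{thm:A} to $\g$ and to the elements $\g_0\exp e'$, which share the set $\CE_w(\g_0)$. The last statement holds because $\CX_0$ depends only on $Z_\bH(X_s)$ and $X_n$.
\end{proof}

\subsection{Examples}
Suppose first that $\g$ is regular semisimple. Then $\CX_0$ is the nilpotent cone, so $e\preceq X$ for every nilpotent $e$. In Theorem \ref{thm:A} we may take $e$ regular in $\bar\fq_g$. Thus $\rdim Y_w(\g)$ is the maximum of $\ell(\up)+\ell(u_{\up})$ over the paths that admit a marking. This is the expression for $\dim X_w(b)$ in terms of reduction paths, in agreement with \cite{He1}.

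Now let $\bG=\mathrm{Sp}_4$, with simple reflections $s_0,s_1,s_2$, where $s_1$ corresponds to the short root. Let $X$ be semisimple and topologically nilpotent, with eigenvalues $\lambda,-\lambda,0,0$ and $\lambda\neq0$. We identify $\mathfrak{sp}_4$ with the space of quadratic forms. Then $X$ has rank two, and its nondegenerate part is split if and only if $\lambda\in L$.

The induced orbit has Jordan type $(2,2)$. It contains two $\breve G$-orbits, corresponding to the split and the anisotropic binary form. By Theorem \ref{thm:C}, $\Ind(X)$ is the one of the same kind as $X$. For $w=s_1$ and for $w=s_0s_2$, the set $\Omega_g$ is the regular nilpotent orbit of $\bar\fq_g$. It gives the split form in the first case and the anisotropic form in the second. Therefore, whatever the valuation of $\lambda$,
$$Y_{s_1}(\exp X)\neq\emptyset\iff\lambda\in L,\qquad Y_{s_0s_2}(\exp X)\neq\emptyset\iff\lambda\notin L.$$
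Both of the corresponding affine Deligne--Lusztig varieties are nonempty.

\end{document}
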